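# The equations of nonlinear acoustics are valid through shock formation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a sound wave of amplitude $\varepsilon$ in a viscous, heat-conducting fluid on a three-dimensional torus, with dissipation of size $\nu$. For arbitrary smooth acoustic data and $\varepsilon^{1+\gamma}\le\nu\le\varepsilon$, $\gamma<1/3$, we prove that the Navier–Stokes–Fourier system and the Kuznetsov, Westervelt and Blackstock–Crighton equations have global smooth solutions when $\varepsilon$ is small. These solutions agree to leading order, uniformly in space and for all time, although for $\nu\ll\varepsilon$ they develop shocks, which may travel in infinitely many directions. We determine exactly which models of the Kaltenbacher–Thalhammer hierarchy have this property. For arbitrary smooth data and $\gamma<1/4$, we also prove the incompressible inviscid limit on the whole lifespan of the Euler solution, past the breaking of the acoustic waves.

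## 1. Introduction

### 1.1 The problem

Let $\mathbb T$ be a flat three-dimensional torus with normalized measure, and let $\Gamma$ be its lattice of wave vectors. The Navier–Stokes–Fourier system is

$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla p=\nu\operatorname{div}\mathbb S,\\
\rho\theta(\partial_t+u\cdot\nabla)S=\nu\operatorname{div}(\kappa_3\nabla\theta)+\nu\,\mathbb S:\nabla u,
\end{gathered}\tag{1}
$$

where $\mathbb S=\kappa_1(\nabla u+\nabla u^T-\frac23\operatorname{div}u\,I)+\kappa_2\operatorname{div}u\,I$. The pressure $p$, internal energy $e$, entropy $S$ and coefficients $\kappa_i$ are smooth functions of $(\rho,\theta)$. We assume Gibbs' relation and $\partial_\rho p,\ c_v,\ \kappa_1,\ \kappa_3>0$, $\kappa_2\ge0$.

Units are chosen so that the rest state has density, temperature and sound speed $1$. Its pressure and entropy are $\bar p,\bar S$. The coefficient of nonlinearity and the diffusivity of sound are the rest values of

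$$
\beta=1+\tfrac12(\partial_\rho^2p)_S=1+\tfrac{B}{2A},\qquad \delta=\tfrac43\kappa_1+\kappa_2+\kappa_3\big(\tfrac1{c_v}-\tfrac1{c_p}\big).
$$

Nonlinear acoustics replaces (1) by one of the equations

$$
\psi_{tt}-\Delta\psi-\nu\delta\Delta\psi_t+\partial_tN(\psi_t,\nabla\psi)=0,\tag{2}
$$

$$
(\partial_t-\nu\chi\Delta)(\psi_{tt}-\Delta\psi-\nu\delta\Delta\psi_t)+\partial_t^2N(\psi_t,\nabla\psi)=0.\tag{3}
$$

Here $\delta,\chi>0$ and $N(P,v)=b_1P^2+b_2|v|^2$. For these models we put $\beta=b_1+b_2$. We always assume $\beta\ne0$.

Equation (2) is Kuznetsov's equation if $b_2=1$ and Westervelt's if $b_2=0$. Equation (3) covers the four Blackstock–Crighton and Brunnhuber–Jordan models in the hierarchy of Kaltenbacher and Thalhammer [KT]. For (3), we determine $\psi_{tt}(0)$ by the consistency condition that (2) holds at $t=0$.

The basic question is whether solutions of (2) and (3) approximate those of (1). For a wave of amplitude $\varepsilon$, the relevant parameter and time variable are

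$$R=\varepsilon/\nu\quad\text{(the acoustic Reynolds number)},\qquad \tau=\varepsilon t .$$

High-intensity sound has $R\gg1$. Shocks of thickness $1/R$ then form at $\tau\sim1$.

### 1.2 Previous results

- In [KT], (3) is derived formally from (1). Its solutions are shown to converge weakly-* to those of (2) as the heat conductivity vanishes, for small data and bounded times.
- Global existence for the models [MU, KL, BK], most recently in [BW], and for (1) [MN] is known for data that are small depending on the dissipation.
- Dekkers, Khodygo and Rozanova-Pierrat [DKR] compare Kuznetsov's equation with the *isentropic* equations in $L^2$, for $t\le C/\varepsilon$. They treat $\nu\sim\varepsilon$ with small data, and $\nu=0$ while the model solution is smooth.
- Schochet [Sc] justified the resonant limit on the torus while the limit solution is smooth. For barotropic fluids, Masmoudi [Ma] identified the Burgers structure of the resonant acoustic interactions and treated $R\to\infty$ while the inviscid limit system has a smooth solution. Danchin [Da] treated large data and long times at *fixed* $R$.
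- After shock formation there are one-dimensional results, such as [DM] for inviscid weakly nonlinear waves and [CKV] for the barotropic inviscid limit. In several dimensions, [GMWZ] treats one already formed shock for a short time. The recent paper [CCVW] treats one planar shock, with data exponentially close to planar.

To my knowledge, no earlier result follows general multidimensional acoustic data through the formation and interaction of shocks with $R$ as large as a power of $1/\varepsilon$. A direct Gronwall argument loses a factor $e^{CR}$.

### 1.3 Results

Define $U=(P,v,\sigma)$ by

$$
\varepsilon U=(p-\bar p,\ u,\ S-\bar S)\ \text{ for (1)},\qquad \varepsilon(P,v)=(-\psi_t,\nabla\psi)\ \text{ for (2), (3)}.
$$

For (2) set $\sigma=0$. For (3), let $\sigma$ solve $(\partial_t-\nu\chi\Delta)(\varepsilon\sigma)=\partial_tN(\psi_t,\nabla\psi)$ with $\sigma(0)=0$.

A unit vector $\omega$ is a *rational direction* if $h\omega\in\Gamma$ for some $h>0$. The least such $h$ is its *height* $h_\omega$. Put $r_\omega=(1,\omega,0)$. An *acoustic field* is a mean-zero field of the form $(P,\nabla\psi,0)$.

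Fix $\psi_0,\psi_1\in C^\infty(\mathbb T)$ with $\int\psi_1=0$. Grouping Fourier modes gives a unique decomposition

$$U_0:=(-\psi_1,\nabla\psi_0,0)=\sum_\omega g_\omega(0,\omega\cdot x)\,r_\omega$$

into real, mean-zero, $2\pi/h_\omega$-periodic profiles. Write $\partial$ for the derivative in their second variable and a dot for $\partial_\tau$. Evolve each profile by Burgers' equation and superpose:

$$
\dot g_\omega+\beta g_\omega\partial g_\omega=\frac{\delta}{2R}\partial^2g_\omega,\qquad G=\sum_\omega g_\omega(\tau,\omega\cdot x-t)\,r_\omega .\tag{4}
$$

**Theorem 1.** *Fix one of the systems (1), (2), (3), the datum $U_0$, and numbers $0<\gamma<1/3$, $\eta>0$. There are $\varepsilon_0,C>0$ with the following property. If $\varepsilon\le\varepsilon_0$ and $1\le R\le\varepsilon^{-\gamma}$, then the solution with $U(0)=U_0$ is smooth for all time. With $K=1+R/(1+\tau)$, it satisfies, for all $\tau\ge0$,*

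$$
\|\nabla^j(U-G)\|_{L^2}\le C\varepsilon^{1-\eta}RK^{j+1/2}\quad(0\le j\le3),\qquad \|U-G\|_{L^\infty}\le C\varepsilon^{1-\eta}R^3 .
$$

*For (1), the same holds if $U(0)=U_0+\varepsilon U_1$ with $U_1$ in a bounded subset of $C^\infty$.*

By reflection, this includes rectangular cavities with rigid, free-slip, insulating walls, for data whose reflections are smooth.

**Corollary 2 (which models are valid).** *In the setting of Theorem 1, let $U_0\ne0$. Compare (1) with a model (2) or (3) having the same datum. If their constants $(\beta,\delta)$ agree, then*

$$\sup_{t\ge0,\ x\in\mathbb T}\big|(p-\bar p,u)-(-\psi_t,\nabla\psi)\big|\le C\varepsilon^{2-\eta}R^3,$$

*which is $o(\varepsilon)$ for $\eta<1-3\gamma$. If the constants do not agree, this supremum is at least $c\varepsilon$ for small $\varepsilon$, with $c>0$ independent of $R$.*

Thus the Kuznetsov and Westervelt equations with the full diffusivity are valid. For a perfect gas, so are the models (BCK) and (BCW) of [KT]. The models (BJK) and (BJW), in the factorized form proposed in [KT], have $\delta=\frac43\kappa_1+\kappa_2$. For a heat-conducting perfect gas they therefore fail at leading order, although they stand at the top of the hierarchy.

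**Corollary 3 (shocks and anomalous absorption).** *Let $G^\infty$ be the superposition (4) of the entropy solutions $g^\infty_\omega$ of the inviscid Burgers equation. If $\varepsilon\to0$ and $R\to\infty$ within the range of Theorem 1, then $\sup_{\tau\geq 0}\|U-G^\infty\|_{L^2}\to0$. Moreover $\|G^\infty(\tau)\|_{L^2}\to0$ as $\tau\to\infty$. Thus the sound is absorbed on the time scale $1/\varepsilon\ll1/\nu$.*

The last result allows vorticity and entropy variations as large as the sound wave. Let $\mathbb P$ be the projection onto mean-zero divergence-free fields.

**Theorem 4 (arbitrary data).** *Let $\Gamma=\mathbb Z^3$. Consider (1) with an arbitrary smooth mean-zero datum $U(0)=U_0+(0,v_0,\sigma_0)$, where $\operatorname{div}v_0=0$. Suppose the incompressible Euler solution $v^E$ with datum $v_0$ is smooth on $[0,T]$. Let $0<\gamma<1/4$ and $\eta>0$. There are $\varepsilon_0,R_0,C$ such that, for $\varepsilon\le\varepsilon_0$ and $R_0\le R\le\varepsilon^{-\gamma}$, the solution is smooth for $0\le\tau\le T$ and*

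$$\|\mathbb Pv-v^E\|_{L^2}\le C/R,\qquad \|U-Y^0-G\|_{L^\infty}\le C\varepsilon^{1-\eta}R^4 .$$

*Here $Y^0$ is the incompressible flow (21), and $G$ is built from the coupled Burgers equations (22).*

I do not claim that $1/3$ and $1/4$ are optimal. Some restriction is necessary: §6 shows that uniform approximation by $G$ fails at $R=1/\varepsilon$. Curved and no-slip boundaries are not treated.

### 1.4 Method

We estimate the acoustic error in $\dot H^{-1}$. A cubic correction of the energy removes all interactions between waves travelling in different directions. What remains is a sum of one-dimensional terms, each controlled by Oleinik's one-sided inequality. This replaces the loss $e^{CR\tau}$ by $(1+\tau)^{1/2}$.

The one-dimensional ingredient goes back to Oleinik, Goodman [Go] and Tadmor [Ta]. The energy corrections follow the normal form and filtering ideas of [Sh, Sc, HITW]. The high-order estimate uses a compensating term as in [MN, Ka].

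## 2. Plane waves

**Notation.** Put

$$\mu=1/R,\qquad a=\mu+(1+\tau)^{-1},\qquad K=Ra,\qquad L=\varepsilon^{-\ell}.$$

Thus $\nu=\varepsilon\mu$, $\mu\le a\le2$ and $1\le K\le2R$. The norm $\|\cdot\|$ is that of $L^2$ or $\ell^2$. The seminorm and product of $\dot H^s$ are $\|\cdot\|_s$ and $\langle\cdot,\cdot\rangle_s$.

Constants in $\lesssim$ do not depend on $\varepsilon$, $R$ or $\tau$. We write $A\lessapprox B$ if $A\lesssim L^nB$ with an *absolute* exponent $n$. The number $\ell>0$ is fixed so small, depending on $\gamma$ and $\eta$, that these finitely many powers of $L$ are dominated by the positive powers of $\varepsilon$ appearing below. Then $\varepsilon$ is taken small.

A *mode* is a pair $\alpha=(\lambda,\omega)$ with $\lambda\in h_\omega\mathbb Z\setminus\{0\}$. It has wave vector $k=\lambda\omega$ and height $h=h_\omega$, and $|\lambda|\ge h\gtrsim1$. Each $k\in\Gamma\setminus\{0\}$ carries exactly two modes, so Young's convolution inequality applies to sums over modes. Put

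$$e_\alpha=e^{i\lambda(\omega\cdot x-\tau/\varepsilon)}r_\omega,\qquad \mathcal A(P,v,\sigma)=(\operatorname{div}v,\nabla P,0).$$

The $e_\alpha$ form an orthogonal basis of the acoustic fields. They satisfy $\|e_\alpha\|^2=2$ and $(\partial_\tau+\varepsilon^{-1}\mathcal A)e_\alpha=0$. We write $G=\sum g_\alpha e_\alpha$. For a real field, the coefficients of $\alpha$ and $\bar\alpha=(-\lambda,\omega)$ are conjugate.

**Lemma 5.** *There is $\tau_0>0$ such that, for all $\omega$ and $R\geq 1$,*

$$\beta\,\partial g_\omega\le(\tau+\tau_0)^{-1}.\tag{5}$$

*For any fixed $n$ and $j\ge0$, with $a_\omega=\min(h_\omega^{-n},a)$ and normalized measure on a period,*

$$\|\partial^jg_\omega\|_{L^\infty}+\|\partial^{j+1}g_\omega\|_{L^1}+\|\partial^j\dot g_\omega\|_{L^1}\lesssim a_\omega K^j .\tag{6}$$

*Proof.* Drop the index $\omega$. Every $C^j$ norm of $g(0)$ is $O(h^{-n})$. The function $z=\beta\partial g$ solves $\dot z+\beta g\partial z+z^2=\frac{\mu\delta}2\partial^2z$, so the maximum principle gives (5).

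Let $M_j=\|\partial^{j+1}g\|_{L^1}$, so that $\|\partial^jg\|_{L^\infty}\lesssim M_j$. The quantity $M_0$ is nonincreasing, and $|\beta|M_0=2\|z_+\|_{L^1}$. Hence $M_0\lesssim\min(h^{-n},(1+\tau)^{-1})$.

Assume $M_i\lesssim a_\omega K^i$ for $i<j$. By Leibniz' rule,

$$\|\partial^{j+1}(g^2)\|_{L^1}\lesssim aM_j+aa_\omega K^j.$$

Apply Duhamel's formula from $\tau_1=\tau-\zeta/(\mu K^2)$, where $0<\zeta\le\frac12$. Since $\mu K^2\ge(1+\tau)^{-1}$, the quantities $a,a_\omega,K$ change by at most a factor $2$ on $[\tau_1,\tau]$. The derivative of the heat kernel at time $s$ has $L^1$ norm $O((\mu s)^{-1/2})$. Therefore

$$M_j(\tau)\le C\zeta^{-1/2}a_\omega K^j+C\zeta^{1/2}\sup_{[\tau_1,\tau]}M_j .$$

If $\tau_1<0$, then $\tau\le1$, and the same bound follows by starting at $0$. Taking $\zeta$ small gives $M_j\lesssim a_\omega K^j$. The equation then gives the bound on $\dot g$. ∎

Choose $n>5/\ell$. Then $\sum_\omega h_\omega^2a_\omega\lesssim a^{1-\ell}\le La$. So (6) and interpolation give

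$$\|\nabla^jG\|_{L^\infty}\lesssim LaK^j,\qquad\|\nabla^{j+1}G\|\lesssim LaK^{j+1/2}.\tag{7}$$

Also $|\lambda g_\alpha|+|\dot g_\alpha|\lesssim a_\omega\min(1,K^2/\lambda^2)$. For the sequences indexed by modes, this gives

$$\|h^2g\|_{\ell^1}\lessapprox a,\qquad \|h^2\lambda g\|+\|h^2\dot g\|\lessapprox R^{1/2},\qquad\|h^2\dot g\|_{\ell^1}\lessapprox R.\tag{8}$$

A *triple* consists of modes $\alpha,\alpha_1,\alpha_2$ with $k=k_1+k_2$. Its phase is $\Omega=\lambda-\lambda_1-\lambda_2$.

**Lemma 6.** *We have $\Omega=0$ if and only if $\omega=\omega_1=\omega_2$. If $\Omega\ne0$, then*

$$\frac1{|\Omega|}\lesssim h_1^2h_2^2,\qquad\frac{|\lambda_1|}{|\Omega|}\lesssim h_1^2|\lambda\lambda_2|.\tag{9}$$

*Proof.* Squaring $k=k_1+k_2$ gives

$$\Omega(2\lambda-\Omega)=-2\lambda_1\lambda_2(1-\omega_1\cdot\omega_2),$$

and the first claim follows. Note that $|\lambda|\lesssim|\lambda_1\lambda_2|$ and $|\lambda_1|\lesssim|\lambda\lambda_2|$. So (9) is clear if $|\Omega|\ge|\lambda|$.

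If $0<|\Omega|<|\lambda|$, the identity forces $\omega_1\ne\omega_2$. Nonzero cross products of lattice vectors are bounded below, so $1-\omega_1\cdot\omega_2\gtrsim(h_1h_2)^{-2}$. This also holds for opposite directions. Hence $|\Omega|\gtrsim|\lambda_1\lambda_2|/(|\lambda|h_1^2h_2^2)$. Since $h_2\le|\lambda_2|$, both bounds follow. ∎

## 3. The bootstrap and high derivatives

With $N=N(P,v)$, equation (3) and its consistency condition are equivalent to

$$
\partial_\tau(P-\varepsilon N)+\tfrac1\varepsilon\operatorname{div}v=\mu\Delta(\delta P+\chi\sigma),\quad
\partial_\tau v+\tfrac1\varepsilon\nabla P=0,\quad
\partial_\tau(\sigma-\varepsilon N)=\mu\chi\Delta\sigma .\tag{10}
$$

Indeed, they say that $\psi_{tt}-\Delta\psi-\nu\delta\Delta\psi_t+\varepsilon\sigma_t$ solves a homogeneous heat equation with zero datum. Equation (2) is equivalent to the first two equations of (10) with $\sigma=0$.

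All our systems have the hyperbolic–parabolic form (13) below. By the classical local theory [VH, Ka], they have unique smooth solutions, which continue as long as $\varepsilon U$ is uniformly small and the $H^4$ norm is bounded.

Let $W=U-G$ and $2\gamma_0=1-3\gamma$, so that $\varepsilon R^3\le\varepsilon^{2\gamma_0}$. We work on a time interval starting at $0$ on which

$$\|\nabla^jW\|\le\varepsilon^{\gamma_0}\mu K^{j-1/2},\qquad0\le j\le3.\tag{11}$$

This holds strictly at $\tau=0$. No constant below depends on the length of the interval. Interpolation and (7) give

$$
\|W\|_{L^3}\lesssim\varepsilon^{\gamma_0}\mu,\qquad
\|\nabla^jU\|_{L^\infty}\lesssim LaK^j\ \ (j=0,1),\qquad
\|\nabla^jU\|\lesssim LaK^{j-1/2}\ \ (j=1,2,3).\tag{12}
$$

We shall also use unknowns of the form $\varepsilon^{-1}\Phi(\varepsilon U)$, where $\Phi$ is a local diffeomorphism fixing $0$. By Moser's estimates, their $L^\infty$ norms and their Lipschitz and $\dot H^s$ seminorms are comparable to those of $U$. Below, $F$ denotes various smooth functions, and products are written schematically.

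**Lemma 7.** *For each fixed integer $s\ge2$ and small $\varepsilon$, we have $\|U\|_s\lesssim L(LK)^s$.*

*Proof.* For (1), take $\varepsilon X_1=\sqrt{\partial_\rho p}\,(\rho-1)$ and $\varepsilon X_2=(u,\sqrt{c_v}\,(\theta-1))$, with coefficients evaluated at rest. For (2), take $X_1=v$ and $X_2=P$. For (3), take $X_1=v$ and $X_2=(P,M_0\sigma)$, where $M_0^2>\chi/\delta$. In all cases

$$
\dot X_1-\tfrac1\varepsilon\mathsf T^*X_2=f_1,\qquad \dot X_2+\tfrac1\varepsilon(\mathsf TX_1+\mathsf AX_2)+\mu\mathsf BX_2=f_2 .\tag{13}
$$

The operators are homogeneous with constant coefficients, and have the following properties.

- $\mathsf A$ is first order and skew-adjoint.
- $\mathsf B$ is second order, and $\langle\mathsf BX_2,X_2\rangle_s\gtrsim\|X_2\|_{s+1}^2$.
- $\mathsf T$ is a multiple of the gradient for (1), and the divergence of a gradient field for the models. Thus $|\widehat{\mathsf TX_1}(k)|\gtrsim|k||\hat X_1(k)|$.

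We have $f_1=-\operatorname{div}(X_1v)$ for (1), and $f_1=0$ for the models. The term $f_2$ is a sum of expressions

$$F(\varepsilon X)X\nabla X,\qquad\nu F(\varepsilon X)\nabla X\nabla X,\qquad\nu\nabla\big(F(\varepsilon X)X\nabla X_2\big).$$

Let $\Lambda=LK$. Then $\|X\|_{L^\infty}\lesssim\mu\Lambda$, $\|\nabla X\|_{L^\infty}\lesssim\mu\Lambda^2$ and $\nu\Lambda\le2\varepsilon L\ll1$. Moser's product and commutator estimates give

$$
\begin{aligned}
\|(f_1,f_2)\|_{s-1}&\lesssim\mu\Lambda\|X\|_s+\mu\nu\Lambda\|X_2\|_{s+1},\\
|\langle f_1,X_1\rangle_s|&\lesssim\mu\Lambda^2\|X\|_s^2+\mu\Lambda\|X\|_s\|X_2\|_{s+1}.
\end{aligned}
$$

Put $J=(1-\nu^2\Delta)^{-1}$ and, for a small $c_0>0$,

$$E=\|X\|_s^2+c_0\nu\langle\mathsf TX_1,JX_2\rangle_s\simeq\|X\|_s^2,\qquad D^2=\|J^{1/2}X_1\|_{s+1}^2+\|X_2\|_{s+1}^2 .$$

The derivative of $\nu\langle\mathsf TX_1,JX_2\rangle_s$ is

$$
\mu\langle\mathsf T\mathsf T^*X_2,JX_2\rangle_s-\mu\langle J\mathsf TX_1,\mathsf TX_1+\mathsf AX_2+\nu\mathsf BX_2\rangle_s+\nu\langle\mathsf Tf_1,JX_2\rangle_s+\nu\langle J\mathsf TX_1,f_2\rangle_s .
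$$

Since $\nu\nabla J^{1/2}$ is bounded, this is at most

$$-c\mu\|J^{1/2}X_1\|_{s+1}^2+C\mu\|X_2\|_{s+1}^2+C\|(f_1,f_2)\|_{s-1}D.$$

Combining it with the $\dot H^s$ energy identity gives $\dot E+c\mu D^2\le C\mu\Lambda^2E$.

Now split frequencies at $M\Lambda$, where $M$ is a large constant and $\nu M\Lambda\le1$. This yields

$$D^2\ge\tfrac12M^2\Lambda^2\big(\|X\|_s^2-(M\Lambda)^{2s}\|X\|^2\big).$$

As $\|X\|\lesssim L$, we obtain $\dot E\le\mu\Lambda^2\big(-(2s+1)E+CL^2\Lambda^{2s}\big)$. Finally, $-\dot\Lambda/\Lambda\le R(1+\tau)^{-2}\le\mu\Lambda^2$. So $E\Lambda^{-2s}$ decreases whenever it exceeds $CL^2$. ∎

Fix $s$ large. By Lemma 7 and (7), the parts of $U$, of $\varepsilon^{-1}\Phi(\varepsilon U)$ and of $G$ at frequencies above $L^2K$ have $H^4$ norm $\lesssim L^{9-s}K^4\lesssim\varepsilon^{10}$. Let $f$ be a sum of bounded Fourier multipliers applied to these fields. Bernstein's inequalities give

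$$
\|\nabla^jf\|\lessapprox K^j\|f\|+\varepsilon^{10}\quad(j\le3),\qquad\|f\|_{L^q}\lessapprox K^{3/2-3/q}\|f\|+\varepsilon^{10}\quad(2\le q\le\infty).\tag{14}
$$

Let $\mathsf P_*$ be the time-independent projection onto frequencies $|k|\le K_*:=2L^2R$. For fields in its range, (14) holds with $R$ in place of $K$. Since $a\ge\varepsilon^{1/3}$, the tails of size $\varepsilon^{10}$ are absorbed by every error bound below, and we omit them.

## 4. Reduction to an acoustic equation

### 4.1 Conservation form

We introduce conserved variables $V=(\pi,m,\varsigma)=U+\varepsilon F(\varepsilon U)U^2$.

- For (3), let $V=(P-\varepsilon N,\ v,\ \sigma-\varepsilon N)$. For (2), use the same $\pi,m$ and put $\varsigma=0$.
- For (1), let $\varepsilon m=\rho u$. Let $\varepsilon\pi$ and $\varepsilon\varsigma$ be the linear Taylor terms of $p$ and $S$, regarded as functions of the mass, momentum and total energy densities.

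Taylor expansion of the conservation laws gives

$$
\dot V+\tfrac1\varepsilon\mathcal AV+\operatorname{div}Q(V,V)=\mu\mathcal DV+\operatorname{div}\mathcal R,\qquad|\mathcal R|\lesssim\varepsilon|U|^3+\varepsilon\mu|U||\nabla U|.\tag{15}
$$

Here $\operatorname{div}Q=\sum_j\partial_jQ_j$ with real symmetric bilinear maps $Q_j$, and $\mathcal D$ is the linearized dissipation.

Let $\Pi$ be the orthogonal projection onto acoustic fields, and put $\Pi_*=\mathsf P_*\Pi$. Then

$$\Pi\mathcal DV=(d_1\Delta\pi+d_3\Delta\varsigma,\ d_2\nabla\operatorname{div}m,\ 0),\qquad d_1+d_2=\delta .$$

For the models, this is read off from (10). For (1), let $\theta_p,\theta_S$ be the derivatives of $\theta(p,S)$ at rest. Thermodynamics gives $\theta_p^2=1/c_v-1/c_p$ and $\theta_S=1/c_p$. Linearization gives $d_1=\kappa_3\theta_p^2$, $d_2=\frac43\kappa_1+\kappa_2$ and $d_3=\kappa_3\theta_p\theta_S$.

The interaction coefficient is the real polynomial

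$$q(\omega;\omega_1,\omega_2)=\tfrac12\sum_j\omega^{(j)}\,r_\omega\cdot Q_j(r_{\omega_1},r_{\omega_2}),$$

where $\omega^{(j)}$ are the coordinates of $\omega$. It satisfies

$$q(\omega;\omega,\omega)=\beta/2.\tag{16}$$

For the models, $\operatorname{div}Q(V,V)=(0,\nabla N(\pi,m),0)$, which gives (16). For (1), the characteristic speed $u\cdot\omega+c$ is simple, with right and left eigenvectors $r_\omega$ and $r_\omega/2$ at rest. So $2q(\omega;\omega,\omega)$ is its derivative along $r_\omega$. This equals $1+(\partial_\rho c)_S=\beta$.

### 4.2 Vorticity and entropy

**Lemma 8.** *We have $\|V-\Pi_*V\|\lessapprox\varepsilon R^{1/2}$.*

*Proof.* Let $\mathcal N$ denote any finite sum of terms

$$\varepsilon^{n_0}\mu^iF(\varepsilon U)\nabla^{j_1}U\cdots\nabla^{j_n}U,\qquad n_0\ge1,\quad j_1+\dots+j_n=i+1\le3,\quad n+i\ge3 .$$

Put the highest derivative in $L^2$ and use (12). Each such term has norm $\lessapprox\varepsilon a^{n+i}K^{1/2}$. Hence $\|\mathcal N\|\lessapprox\varepsilon R^{1/2}a^3$.

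Consider (1), and put $\vartheta=\theta_pP+\theta_S\sigma$. By Gibbs' relation, $\rho^{-1}\nabla p+(\theta-1)\nabla S$ is a gradient. Therefore, with the $\kappa_i$ evaluated at rest,

$$
\begin{aligned}
\dot v&=v\times\operatorname{curl}v+\vartheta\nabla\sigma+\mu\kappa_1\Delta v+\text{a gradient}+\mathcal N,\\
\dot\sigma&=-v\cdot\nabla\sigma+\mu\kappa_3\Delta\vartheta+\mathcal N,\\
\nu\operatorname{div}\dot v&=-\mu\Delta P+\mathcal N .
\end{aligned}
$$

The term $\Delta P$ cancels in the equation for $\tilde\sigma=\sigma+\nu\kappa_3\theta_p\operatorname{div}v$. Replacing $\nabla\sigma$ and $\Delta\sigma$ on the right by $\nabla\tilde\sigma$ and $\Delta\tilde\sigma$ only changes $\mathcal N$.

Let $\Pi_0$ project onto mean-zero fields $(0,v,\sigma)$ with $\operatorname{div}v=0$. Then $Y=(0,Y_v,Y_\sigma):=\Pi_0(0,v,\tilde\sigma)$ solves

$$\dot Y-\mu D_0\Delta Y=\Pi_0\mathcal Q(U,\nabla Y)+f,\qquad\|f\|\lessapprox\varepsilon R^{1/2}a^3,\qquad\|Y(0)\|\lesssim\varepsilon .\tag{17}$$

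Here $D_0$ multiplies $Y_v$ by $\kappa_1$ and $Y_\sigma$ by $\kappa_3/c_p$, and

$$\mathcal Q(U,\nabla Y)=(0,\ v\times\operatorname{curl}Y_v+\vartheta\nabla Y_\sigma,\ -v\cdot\nabla Y_\sigma).$$

For (3), $Y=\Pi_0V$ satisfies (17) with $\mathcal Q=0$ and $D_0=\chi$, by (10). For (2), $Y=\Pi_0V=0$. In every case $\|\Pi_0V-Y\|\lessapprox\varepsilon$. The mean of $V$ is conserved and is $O(\varepsilon)$. So it suffices to bound $y=\mathsf P_*Y$.

This field satisfies (17) with $\Pi_0$ replaced by $\mathsf P_*\Pi_0$. Thus $\|\dot y\|\lessapprox\|\nabla y\|+\|f\|$. By Sobolev's inequality,

$$\tfrac12\tfrac d{d\tau}\|y\|^2+c\mu\|\nabla y\|^2\le\langle\mathcal Q(G,\nabla y),y\rangle+C\|W\|_{L^3}\|\nabla y\|^2+\|f\|\|y\| .$$

The term containing $W$ is absorbed, by (12).

To treat the term containing $G$, let $\Xi=-\sum_\omega(\partial^{-1}g_\omega)(\tau,\omega\cdot x-\tau/\varepsilon)\,r_\omega$, using mean-zero primitives. By (6), $\|\Xi\|_{W^{1,\infty}}\lessapprox1$ and $\|\varepsilon\dot\Xi-G\|_{L^\infty}\lessapprox\varepsilon$. Put $I=\varepsilon\langle\mathcal Q(\Xi,\nabla y),y\rangle$, so that $|I|\lessapprox\varepsilon R\|y\|^2$. One integration by parts and Poincaré's inequality give

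$$
|\dot I-\langle\mathcal Q(G,\nabla y),y\rangle|\lessapprox\varepsilon\|\nabla y\|(\|y\|+\|\dot y\|)\lessapprox\varepsilon\|\nabla y\|^2+\varepsilon R\|f\|\|y\| .
$$

Hence $E=\frac12\|y\|^2-I\simeq\|y\|^2$ satisfies $\dot E\le-c\mu E+C\|f\|\sqrt E$. Since $a^3\lesssim\mu+(1+\tau)^{-3}$, integration gives $\|y\|\lessapprox\varepsilon R^{1/2}$. ∎

### 4.3 The acoustic equation

For fields in the range of $\Pi_*$, define

$$\mathcal M(Z)=\dot Z+\tfrac1\varepsilon\mathcal AZ-\tfrac{\mu\delta}2\Delta Z+\Pi_*\operatorname{div}Q(Z,Z).$$

**Lemma 9.** *There is a real field $Z$ in the range of $\Pi_*$ such that*

$$\|Z-U\|\lessapprox\varepsilon R^{1/2},\qquad\|Z\|_{L^\infty}\lessapprox a,\qquad\|\mathcal M(Z)\|_{-1}\lessapprox\varepsilon R^{1/2}a .$$

*Proof.* Let $Z_1=\Pi_*V=(\pi_*,m_*,0)$ and $d=(d_1-d_2)/2$. Lemma 8 and (14) give $\|V-Z_1\|_{L^\infty}\lessapprox\varepsilon R^2a^{3/2}\lesssim a$. They also give

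$$\|Q(V,V)-Q(Z_1,Z_1)\|+\mu\|\nabla\varsigma\|+\|\mathcal R\|\lessapprox\varepsilon R^{1/2}a .$$

So (15) yields

$$\mathcal M(Z_1)=\mu d(\Delta\pi_*,-\Delta m_*,0)+f,\qquad\|f\|_{-1}\lessapprox\varepsilon R^{1/2}a .$$

In particular, $\varrho=\dot\pi_*+\varepsilon^{-1}\operatorname{div}m_*$ satisfies $\|\varrho\|_{-1}\lessapprox a$.

Put $Z_2=-\nu d(0,\nabla\pi_*,0)$ and $Z=Z_1+Z_2$. Then

$$(\partial_\tau+\tfrac1\varepsilon\mathcal A)Z_2=-\mu d(\Delta\pi_*,-\Delta m_*,0)-\nu d(0,\nabla\varrho,0).$$

The first term cancels the leading term of $\mathcal M(Z_1)$. Since $\nu K_*\lessapprox\varepsilon$, each of $\nu\|\nabla\varrho\|_{-1}$, $\|Z_2\|$ and $\mu\|\Delta Z_2\|_{-1}$ is $\lessapprox\varepsilon a$. Bernstein's inequality gives $\|Z_2\|_{L^\infty}\lessapprox a$. Hence also $\|Q(Z,Z)-Q(Z_1,Z_1)\|\lessapprox\varepsilon a$. ∎

## 5. Stability of the shock pattern

### 5.1 An approximate solution

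**Lemma 10.** *There is a real field $Z^{\rm ap}$ in the range of $\Pi_*$ such that*

$$\|Z^{\rm ap}-G\|+\|\mathcal M(Z^{\rm ap})\|_{-1}\lessapprox\varepsilon R^{1/2}a,\qquad\|Z^{\rm ap}\|_{L^\infty}\lessapprox a .$$

*Proof.* The coefficient of $e_\alpha$ in $\Pi\operatorname{div}Q(G,G)$ is the sum over triples

$$i\lambda\sum q(\omega;\omega_1,\omega_2)\,e^{i\Omega\tau/\varepsilon}g_{\alpha_1}g_{\alpha_2}.$$

By Lemma 6 and (16), the terms with $\Omega=0$ are exactly the Burgers nonlinearity in (4). To remove the others, set

$$
Z^{\rm ap}=\Pi_*G+\mathcal C,\qquad\mathcal C=\sum_{|\lambda|\le K_*}c_\alpha e_\alpha,\qquad c_\alpha=-\varepsilon\lambda\sum_{\Omega\ne0}\frac q\Omega e^{i\Omega\tau/\varepsilon}g_{\alpha_1}g_{\alpha_2}.
$$

Use $|\lambda|\le|\lambda_1|+|\lambda_2|$, the first bound of (9), and (8). They give

$$\|\mathcal C\|\lesssim\varepsilon\|h^2\lambda g\|\,\|h^2g\|_{\ell^1}\lessapprox\varepsilon R^{1/2}a,$$

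and so $\|\mathcal C\|_{L^\infty}\lessapprox\varepsilon R^2a$. Differentiating the exponentials in $c_\alpha$ cancels the nonresonant terms. What remains is

$$
\mathcal M(Z^{\rm ap})=-2\varepsilon\sum_{|\lambda|\le K_*}\lambda e_\alpha\sum_{\Omega\ne0}\frac q\Omega e^{i\Omega\tau/\varepsilon}\dot g_{\alpha_1}g_{\alpha_2}-\tfrac{\mu\delta}2\Delta\mathcal C+\Pi_*\operatorname{div}\big(Q(Z^{\rm ap},Z^{\rm ap})-Q(G,G)\big).
$$

In $\dot H^{-1}$, the first term is $\lesssim\varepsilon\|h^2\dot g\|\|h^2g\|_{\ell^1}$, and the other two are $\lessapprox\|\mathcal C\|$. Now apply (8). ∎

### 5.2 The main estimate

**Proposition 11.** *The difference $w=Z-Z^{\rm ap}$ satisfies $\|w\|_{-1}\lessapprox\varepsilon RK^{-1/2}$.*

*Proof.* **Step 1: the energy identity.** Put $f=\mathcal M(Z)-\mathcal M(Z^{\rm ap})$ and $\widetilde W=Z+Z^{\rm ap}-2G$. Then

$$\dot w+\tfrac1\varepsilon\mathcal Aw-\tfrac{\mu\delta}2\Delta w+\Pi_*\operatorname{div}\big(2Q(G,w)+Q(\widetilde W,w)\big)=f,\qquad\|f\|_{-1}\lessapprox\varepsilon R^{1/2}a .$$

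We have $\widetilde W-W=(Z-U)+(Z^{\rm ap}-G)$. By Lemmas 9 and 10 and Bernstein's inequality, its $L^3$ norm is $\lessapprox\varepsilon R\le\varepsilon^{1/3}\mu$. With (12), this gives $\|\widetilde W\|_{L^3}=o(\mu)$.

Write $w=\sum i\lambda\phi_\alpha e_\alpha$. Then $\|w\|_{-1}^2=2\|\phi\|^2$ and $\|w\|^2=2\|\lambda\phi\|^2$. The equation gives

$$\|\dot\phi\|\lessapprox\|w\|+\|f\|_{-1}.\tag{18}$$

Take the $\dot H^{-1}$ product of the equation with $w$. The term containing $\widetilde W$ is at most

$$C\|\widetilde W\|_{L^3}\|w\|\|\nabla\Delta^{-1}w\|_{L^6}=o(\mu)\|w\|^2.$$

Hence

$$\tfrac12\tfrac d{d\tau}\|\phi\|^2+c\mu\|w\|^2\le\mathcal I+C\|f\|_{-1}\|\phi\|,$$

where, summing over triples,

$$\mathcal I=-2\operatorname{Re}\sum i\lambda_2\,q(\omega;\omega_1,\omega_2)\,e^{i\Omega\tau/\varepsilon}g_{\alpha_1}\phi_{\alpha_2}\overline{\phi_\alpha}.$$

**Step 2: symmetrization.** In the complex conjugate of this sum, relabel $(\alpha,\alpha_1,\alpha_2)$ as $(\alpha_2,\bar\alpha_1,\alpha)$. This gives

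$$
\mathcal I=\sum i\,b\,e^{i\Omega\tau/\varepsilon}g_{\alpha_1}\phi_{\alpha_2}\overline{\phi_\alpha},\qquad b=\lambda\,q(\omega_2;\omega_1,\omega)-\lambda_2\,q(\omega;\omega_1,\omega_2).
$$

Since $q$ is a polynomial, $|b|\lesssim|\lambda-\lambda_2|+|\lambda||\omega-\omega_2|$. Moreover $\lambda-\lambda_2=\lambda_1+\Omega$ and $\lambda(\omega-\omega_2)=k_1-(\lambda-\lambda_2)\omega_2$. Hence $|b|\lesssim|\lambda_1|+|\Omega|$. The second bound of (9) now gives

$$|b/\Omega|\lesssim h_1^2|\lambda\lambda_2|\qquad(\Omega\ne0).\tag{19}$$

**Step 3: resonant terms.** If $\Omega=0$, the three directions coincide and $b=\beta\lambda_1/2$. Let $\phi_\omega$ be the real periodic function with Fourier coefficients $\phi_{(\lambda,\omega)}$. By (5), the resonant part of $\mathcal I$ is

$$\sum_\omega\frac\beta2\int\partial g_\omega\,\phi_\omega^2\le\frac{\|\phi\|^2}{2(\tau+\tau_0)}.$$

This bound is independent of $R$ and of the number of directions that carry shocks.

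**Step 4: nonresonant terms.** Define

$$\mathcal B=\varepsilon\sum_{\Omega\ne0}\frac b\Omega e^{i\Omega\tau/\varepsilon}g_{\alpha_1}\phi_{\alpha_2}\overline{\phi_\alpha}.$$

The relabelling in Step 2 reverses the signs of $b$ and $\Omega$, so $\mathcal B$ is real. By (19) and (8),

$$|\mathcal B|\lessapprox\varepsilon\|w\|^2\lessapprox\varepsilon R^2\|\phi\|^2.\tag{20}$$

Differentiating the exponentials in $\mathcal B$ produces the nonresonant part of $\mathcal I$. By (8), (18) and (19), the other terms of $\dot{\mathcal B}$ are bounded by

$$
C\varepsilon\big(\|h^2\dot g\|_{\ell^1}\|w\|^2+\|h^2g\|_{\ell^1}\|w\|K_*\|\dot\phi\|\big)\lessapprox\varepsilon R\|w\|^2+\varepsilon R^2\|f\|_{-1}\|\phi\| .
$$

Because $\varepsilon R^2\le\varepsilon^{1/3}$, these are absorbed by the dissipation and the forcing term.

**Step 5: integration.** Let $E=\frac12\|\phi\|^2-\mathcal B$. By (20), $E\simeq\|\phi\|^2$, and $|\mathcal B|/(\tau+\tau_0)$ is absorbed by the dissipation. Poincaré's inequality then gives

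$$\dot E\le\Big(\frac1{\tau+\tau_0}-2c\mu\Big)E+C\|f\|_{-1}\sqrt E,\qquad\sqrt{E(0)}\lessapprox\varepsilon R^{1/2}.$$

Therefore

$$
\sqrt{E(\tau)}\lessapprox\varepsilon R^{1/2}(1+\tau)^{1/2}\Big(e^{-c\mu\tau}+\int_0^\tau e^{-c\mu(\tau-s)}\frac{a(s)\,ds}{(1+s)^{1/2}}\Big).
$$

For $\tau\le R$, the bracket is bounded. For $\tau>R$, split the integral at $\tau/2$. The bracket times $(1+\tau)^{1/2}$ is then

$$\lesssim1+(1+\tau)^{1/2}(1+\mu\tau)e^{-c\mu\tau/2}\lesssim R^{1/2}.$$

In both cases, $\sqrt E\lessapprox\varepsilon R^{1/2}a^{-1/2}=\varepsilon RK^{-1/2}$. ∎

### 5.3 Proof of Theorem 1

Write $W=w+(U-Z)+(Z^{\rm ap}-G)$. By Proposition 11 and Lemmas 9 and 10, the part of $W$ at frequencies up to $L^2K$ has $L^2$ norm $\lessapprox\varepsilon RK^{1/2}$. The rest is $O(\varepsilon^{10})$ in $H^4$. Hence

$$\|\nabla^jW\|\lessapprox\varepsilon RK^{j+1/2}\le2\varepsilon R^3\,\mu K^{j-1/2}\le2\varepsilon^{2\gamma_0}\mu K^{j-1/2},\qquad0\le j\le3 .$$

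For small $\ell$ and $\varepsilon$, this strictly improves (11). By continuity and Lemma 7, the solution is global and these bounds hold for all $\tau$. The uniform bound follows from Agmon's inequality $\|W\|_{L^\infty}^2\lesssim\|W\|_{H^1}\|W\|_{H^2}$. ∎

## 6. Consequences

**Proof of Corollary 2.** The field $G$ depends on the system only through $(\beta,\delta)$. This proves the first claim.

For the second, let $\tilde G$ correspond to $(\tilde\beta,\tilde\delta)\ne(\beta,\delta)$. Choose $\omega$ with $g_\omega(0)\ne0$, and write $g=g_\omega$, $\tilde g=\tilde g_\omega$. One recovers $g$ by averaging $\frac12r_\omega\cdot G$ over the closed planes normal to $\omega$. By Theorem 1, it therefore suffices to bound $\mathsf d=\sup|g-\tilde g|$ from below, uniformly in $R$.

By (5), there is $T$, independent of $R$, such that $\|g(T)\|^2\le\frac12\|g(0)\|^2$. Put $I=\mu\int_0^T\|\partial g\|^2d\tau$, and define $\tilde I$ in the same way. The energy identity $\delta I=\|g(0)\|^2-\|g(T)\|^2$ and its analogue for $\tilde g$ give $I\gtrsim1$ and $|\delta I-\tilde\delta\tilde I|\lesssim\mathsf d$. By (6),

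$$|I-\tilde I|=\mu\Big|\int_0^T\langle g-\tilde g,\partial^2(g+\tilde g)\rangle\,d\tau\Big|\lesssim\mathsf d .$$

Hence $|\delta-\tilde\delta|\lesssim\mathsf d$.

If $\delta=\tilde\delta$, test both Burgers equations with a primitive of $\varphi=g(0)^2-\int g(0)^2$, which is not zero. This gives

$$|\beta-\tilde\beta|\,\Big|\int_0^{T_1}\langle g^2,\varphi\rangle\,d\tau\Big|\lesssim\mathsf d.$$

Since $\|\dot g\|_{L^1}\lesssim1$, the integral is bounded below for a small fixed $T_1$. So $|\beta-\tilde\beta|\lesssim\mathsf d$. ∎

**Proof of Corollary 3.** By the classical vanishing viscosity limit [Ho], each $g_\omega$ converges to $g^\infty_\omega$ in $C([0,T];L^2)$ for every $T$. The proof of Lemma 5 bounds both functions by $C\min(h_\omega^{-n},(1+\tau)^{-1})$. This controls large heights and large times uniformly. Now apply Theorem 1. ∎

**Failure at $R=1/\varepsilon$.** Take $g$ as in the proof of Corollary 2. We have $I\gtrsim1$ and $\|\partial g\|^2\lesssim\|\partial g\|_{L^\infty}\lesssim R$. So $\|\partial g(\tau)\|_{L^\infty}\gtrsim R$ at some $\tau\in[c,T]$. Since $\|\partial^2g\|_{L^\infty}\lesssim R^2$, a translation by $c_1\tau/R$ changes $g$ by a fixed amount in $L^\infty$, if $c_1>0$ is small and fixed.

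By Galilean invariance of (1), choosing $U_1=(0,c_1\omega,0)$ instead of $U_1=0$ translates the solution by $c_1\varepsilon\tau\omega$, up to an additive $O(\varepsilon)$. For $R=1/\varepsilon$, these two solutions therefore cannot both be uniformly $o(1)$-close to $G$.

## 7. Arbitrary data: proof of Theorem 4

Constants may now depend on $T$, so $a\simeq1$ and $K\simeq R$. Let $Y^0=(0,v^0,\sigma^0)$ have datum $(0,v_0,\sigma_0)$ and solve

$$\dot v^0+\mathbb P(v^0\cdot\nabla v^0)=\mu\kappa_1\Delta v^0,\qquad\dot\sigma^0+v^0\cdot\nabla\sigma^0=\mu\kappa_3c_p^{-1}\Delta\sigma^0 .\tag{21}$$

We use the incompressible inviscid limit [Co]: for $R\ge R_0$, $v^0$ exists on $[0,T]$, is bounded in every $H^s$ uniformly in $R$, and satisfies $\|v^0-v^E\|\lesssim\mu$. Hence $Y^0$ and $\dot Y^0$ are uniformly bounded in every $H^s$.

### 7.1 The profiles

For modes $\alpha,\alpha_2$, put $\xi=k-k_2$ and

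$$\mathfrak q_\xi(\omega,\omega_2)=\sum_j\omega^{(j)}r_\omega\cdot Q_j\big(\hat Y^0(\xi),r_{\omega_2}\big).$$

The profile equations are

$$
\dot g_\omega+\beta g_\omega\partial g_\omega+(\mathcal Sg)_\omega=\tfrac{\mu\delta}2\partial^2g_\omega,\qquad(\mathcal Sg)_\alpha=i\lambda\sum_{\alpha_2:\ \lambda_2=\lambda}\mathfrak q_\xi(\omega,\omega_2)\,g_{\alpha_2}.\tag{22}
$$

The operator $\mathcal S$ scatters waves between directions. We must show that, together with harmonic generation, it does not drive energy to arbitrarily large heights.

Since $\hat Y^0(0)=0$, only terms with $\xi=\lambda(\omega-\omega_2)\ne0$ occur. For these, $\omega_2$ is the reflection of $\omega$ in $\xi^\perp$, and $2\lambda\,\omega\cdot\xi=|\xi|^2$. The number $h_\omega\,\omega\cdot\xi$ is a nonzero integer. Hence

$$h_\omega\le|\lambda|\le|\xi|^2h_\omega,\qquad h_\omega^{-1}\le|\omega\cdot\xi|\le|\xi|^2h_\omega^{-1},\tag{23}$$

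and the same holds for $\omega_2$. Join $\omega$ and $\omega_2$ by an *edge* if such a term has $|\xi|^{100}\le|\lambda|$. The next lemma is in the spirit of Bourgain's separation lemma [Bo].

**Lemma 12.** *The supremum $H_\omega$ of the heights in the connected component of $\omega$ satisfies $H_\omega\lesssim h_\omega^2$.*

*Proof.* By (23), an edge at a vertex of height $h$ has $|\xi|\le h^{1/98}$, and its other end has height at most $h^{50/49}$. It is therefore enough to prove $H_\omega\le h^2$ when $h=h_\omega$ is large. The finitely many smaller heights are then handled by passing to the first vertex of large height along a path.

Suppose $H_\omega>h^2$. There is a simple path $\omega_1,\dots,\omega_n$ with $h_1\le h$, $h_n>h^2$, and $h<h_i\le h^2$ for $1<i<n$. Then $h_2\le h^{50/49}$ and $h_{n-1}\ge h^{49/25}$. The vector $\xi_i$ of the edge from $\omega_i$ to $\omega_{i+1}$ has length at most $M=h^{1/49}$.

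Consecutive edge vectors are not parallel, because the path is simple. For $1<i<n$, let $E_i$ be the plane spanned by $\xi_{i-1}$ and $\xi_i$. Let $p_i$ be the length of the projection of $\omega_i$ onto $E_i$. By (23) and integrality,

$$(Mh_i)^{-1}\le p_i\le2M^3/h_i .$$

Reflection in $\xi_i^\perp$ preserves $E_i$. So the projection of $\omega_{i+1}$ onto $E_i$ also has length $p_i$.

Suppose $E_{i+1}\ne E_i$. Then $\xi_{i-1},\xi_i,\xi_{i+1}$ are independent integer vectors whose products with $\omega_{i+1}$ are at most $2M^4/h$ in size. Cramer's rule gives $1\le6M^6/h$, which is false for large $h$.

So all the planes coincide, and $p_2=p_{n-1}$. This gives $h_{n-1}\le2M^4h_2\le2h^{54/49}$, a contradiction. ∎

**Lemma 13.** *System (22), with the initial profiles of $U_0$, has a solution on $[0,T]$ that satisfies (6)–(8) and $\beta\,\partial g_\omega\le C$, uniformly in $R$.*

*Proof.* First restrict (22) to finitely many directions. By (23), $\mathcal S$ then maps $L^2$ boundedly into every $H^s$, so the restricted system has a smooth solution on $[0,T]$. We prove bounds independent of the restriction. Compactness then gives a solution of (22).

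Differentiate $\sum H_\omega^{2n}|g_\alpha|^2$. The Burgers terms make a nonpositive contribution, because the weight depends only on $\omega$. After symmetrization, the coefficient of $g_{\alpha_2}\overline{g_\alpha}$ coming from $\mathcal S$ has modulus

$$|\lambda|\,\big|H_\omega^{2n}\mathfrak q_\xi(\omega,\omega_2)-H_{\omega_2}^{2n}\mathfrak q_\xi(\omega_2,\omega)\big| .$$

If $|\xi|^{100}\le|\lambda|$, the two weights agree. Since $|\lambda||\omega-\omega_2|=|\xi|$, the modulus is then $\lesssim H_\omega^{2n}|\xi||\hat Y^0(\xi)|$. Otherwise, Lemma 12 bounds it by $C|\xi|^{C_n}|\hat Y^0(\xi)|$. Young's and Gronwall's inequalities give $|g_\alpha|\lesssim h_\omega^{-n}$ for every $n$.

In the sum defining $\mathcal S$ we have $h_{\omega_2}\ge|\lambda|/|\xi|^2$. Therefore $|(\mathcal Sg)_\alpha|\lesssim|\lambda|^{1-n}$ for every $n$. Each profile thus solves Burgers' equation with a force that is $O(h_\omega^{-n})$ in every $C^j$, for every $n$.

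On $[0,T]$, such a force adds a constant to the bound in (5). It adds $O(h_\omega^{-n})$ to the bound for $M_0$ and to the Duhamel inequality in the proof of Lemma 5. That proof therefore gives (6), and (7) and (8) follow. ∎

### 7.2 The error estimate

Assume (11) with $W=U-Y^0-G$ and $2\gamma_0=1-4\gamma$. Then (12), Lemma 7, (14), (15) and the equation in (17) hold as before. We now account for the terms containing $Y^0$.

**Vorticity and entropy.** Equations (21) say that $\dot Y^0-\mu D_0\Delta Y^0=\Pi_0\mathcal Q(Y^0,\nabla Y^0)$. So $Y-Y^0$ satisfies (17) with the additional term $\Pi_0\mathcal Q(U-Y^0,\nabla Y^0)$.

Let $Z_1=\Pi_*V$. By the definition of $Y$ and by (15),

$$\|U-Z_1-Y\|\lessapprox\varepsilon,\qquad\|Z_1+\varepsilon\partial_\tau\mathcal A^{-1}Z_1\|\lessapprox\varepsilon .$$

Set

$$y=\mathsf P_*\big(Y-Y^0+\varepsilon\Pi_0\mathcal Q(\mathcal A^{-1}Z_1,\nabla Y^0)\big).$$

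The added term is $\lessapprox\varepsilon$ in $H^1$. Its time derivative cancels $\Pi_0\mathcal Q(Z_1,\nabla Y^0)$, up to an error $\lessapprox\varepsilon$ in $L^2$. Thus $y$ satisfies the truncated form of (17) with the single additional term $\mathsf P_*\Pi_0\mathcal Q(y,\nabla Y^0)$.

The energy estimate of Lemma 8 acquires the terms

$$\langle\mathcal Q(Y^0,\nabla y)+\mathcal Q(y,\nabla Y^0),y\rangle\lesssim\|y\|^2 .$$

Here we integrated by parts and used $\operatorname{div}y_v=0$. The constant does not involve $L$. Gronwall's inequality gives

$$\|Y-Y^0\|+\|V-Z_1-Y^0\|\lessapprox\varepsilon R^{1/2}.\tag{24}$$

**The acoustic equation.** Using (24), the proof of Lemma 9 gives the same bounds with $U$ replaced by $U-Y^0$ and $\mathcal M$ replaced by

$$\mathcal M'(Z)=\mathcal M(Z)+2\Pi_*\operatorname{div}Q(Y^0,Z)-F^0,\qquad F^0=\Pi_*\big(\mu\mathcal DY^0-\operatorname{div}Q(Y^0,Y^0)\big).$$

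Both $F^0$ and $\dot F^0$ are bounded in every $H^s$.

**The approximate solution.** The resonant part of $2\Pi\operatorname{div}Q(Y^0,G)$ is the term $\mathcal Sg$ in (22). To remove the rest, and also $F^0$, add to $\mathcal C$ the field

$$
\varepsilon\mathcal A^{-1}F^0-\varepsilon\sum_{|\lambda|\le K_*}\lambda e_\alpha\sum_{\lambda_2\ne\lambda}\frac{\mathfrak q_\xi(\omega,\omega_2)}{\lambda-\lambda_2}e^{i(\lambda-\lambda_2)\tau/\varepsilon}g_{\alpha_2}.
$$

Since $\lambda^2$ and $\lambda_2^2$ are integers, $|\lambda-\lambda_2|^{-1}\le|\lambda|+|\lambda_2|\lesssim|\xi||\lambda_2|$. So the added field has $L^2$ norm $\lesssim\varepsilon(1+\|\lambda^2g\|)$. The terms obtained by differentiating $F^0$, $\mathfrak q_\xi$ and $g$ have $\dot H^{-1}$ norm $\lesssim\varepsilon(1+\|\lambda g\|+\|\lambda\dot g\|)$. By (6), both quantities are $\lessapprox\varepsilon R^{3/2}$.

Bernstein's inequality gives $\|\mathcal C\|_{L^\infty}\lessapprox\varepsilon R^3$ and $\|\mathcal C\|_{L^3}\lessapprox\varepsilon R^2\le\varepsilon^{1/4}\mu$. As in Lemma 10, we conclude that

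$$\|Z^{\rm ap}-G\|+\|\mathcal M'(Z^{\rm ap})\|_{-1}\lessapprox\varepsilon R^{3/2}.$$

We still have $\|\widetilde W\|_{L^3}=o(\mu)$.

**Stability.** In Proposition 11, the symmetrized sum $\mathcal I$ acquires the terms

$$
\sum i\,b'e^{i(\lambda-\lambda_2)\tau/\varepsilon}\phi_{\alpha_2}\overline{\phi_\alpha},\qquad2b'=\lambda\,\mathfrak q_\xi(\omega_2,\omega)-\lambda_2\,\mathfrak q_\xi(\omega,\omega_2).
$$

From $\lambda(\omega-\omega_2)=\xi-(\lambda-\lambda_2)\omega_2$ we get $|b'|\lesssim(|\xi|+|\lambda-\lambda_2|)|\hat Y^0(\xi)|$. The terms with $|\lambda-\lambda_2|\le1$ therefore sum to $O(\|\phi\|^2)$.

For the other terms, add to $\mathcal B$ the sum

$$\varepsilon\sum_{|\lambda-\lambda_2|>1}\frac{b'}{\lambda-\lambda_2}e^{i(\lambda-\lambda_2)\tau/\varepsilon}\phi_{\alpha_2}\overline{\phi_\alpha}.$$

The coefficients $b'/(\lambda-\lambda_2)$ and their time derivatives are $\lesssim|\xi|\big(|\hat Y^0(\xi)|+|\partial_\tau\hat Y^0(\xi)|\big)$, which is summable in $\xi$. So the bounds of Step 4 remain true. In Step 3 we use $\beta\,\partial g_\omega\le C$.

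We obtain $\dot E\le CE+C\|f\|_{-1}\sqrt E$, and hence $\|w\|_{-1}\lessapprox\varepsilon R^{3/2}$. As in §5.3,

$$\|\nabla^jW\|\lessapprox\varepsilon R^{j+5/2}\lesssim\varepsilon^{2\gamma_0}\mu K^{j-1/2},\qquad0\le j\le3 .$$

This closes the bootstrap on $[0,T]$ and gives $\|W\|_{L^\infty}\lessapprox\varepsilon R^4$. Finally, (24) and $\|v^0-v^E\|\lesssim\mu$ give $\|\mathbb Pv-v^E\|\lesssim1/R$. ∎
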